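\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vd}{\vc{d}}
\newcommand{\vh}{\vc{h}}
\newcommand{\vf}{\vc{f}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Hs}{\mathcal{H}^1}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ae}{\mathcal{A}_\ep}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

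\title{Evolution of non-isothermal Ericksen-Leslie flows\\ with unequal Frank constants in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $3D$ Ericksen-Leslie system with a director of unit length, arbitrary positive splay, twist and bend constants, the full Leslie stress, and transport coefficients depending on the temperature. For periodic initial data of finite energy, without restrictions on size, symmetry or range, we construct global-in-time weak solutions whose equations contain no defect measures. The elastic force is expressed through the molecular field. The construction uses a singular bulk potential and the energy-entropy formulation of Feireisl, Rocca, Schimperna and Zarnescu. To remove the penalization, we prove a small energy estimate that needs no monotonicity formula, and we show that viscosity prevents the elastic force from concentrating.
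\end{abstract}

\tableofcontents

\section{Introduction}
\label{i}

This paper concerns the global solvability of the equations of Ericksen and Leslie \cite{Eri,Les} in three space dimensions when the elastic constants of the liquid crystal are different. The unknowns are the \emph{velocity} $\vu(t,x)$, the \emph{director} $\vd(t,x)$, with $|\vd|=1$, and the \emph{absolute temperature} $\vt(t,x)$.

In two dimensions, global weak solutions of the isothermal system with unequal constants were obtained by Hong and Xin \cite{HX} and by Wang and Wang \cite{WW}. In three dimensions, strong solutions exist for a short time, and the penalized problems of Lin and Liu \cite{LL} converge to them, see \cite{FHM,HLX}. The global existence of weak solutions is listed as an open problem in \cite{LWs,WW} and, more recently, in \cite{DLS}. The published results for large data concern the simplified system with one elastic constant. They require either a director with values in a hemisphere (Lin and Wang \cite{LW}, see also \cite{BN}) or axial symmetry (Kortum and Wang \cite{KW}). For unequal constants, the closest work is that of Lasarzik \cite{Las1,Las2}, who constructed measure-valued and dissipative solutions. In his measure-valued formulation, both the elastic stress and the molecular field are represented by generalized Young measures. Here we show that, for arbitrary Frank constants, the molecular field and the elastic force can be identified as the functions prescribed by the model.

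Our starting point is the treatment of $Q$-tensor flows by Feireisl, Rocca, Schimperna and Zarnescu \cite{FRSZ}, which builds on \cite{BM,FFRS}. In that work a singular potential keeps the order parameter bounded although no maximum principle is available. The convexity of the potential converts the dissipation into a bound on second derivatives, and the heat equation is replaced by an energy balance and an entropy inequality. We use this scheme as a penalization of the constraint $|\vd|=1$, since unequal Frank constants also destroy the maximum principle.

In comparison with \cite{FRSZ}, the new difficulty is that the bound on second derivatives is lost when the penalization is removed, so that $|\nabla\vd|^2$ may concentrate. As in \cite{LW}, we work on time slices where the molecular field is bounded in $L^2$. However, the monotonicity formula on which \cite{LW} rests is not known for unequal constants, even for minimizers (cf.~\cite[Section 1]{LWs}). We proceed in two steps.
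\begin{itemize}
\item We show that a concentration of very small energy would have to be a straight thread, one half of which is again a concentration of the same kind. This leads to a small energy estimate, and confines concentrations to sets of finite length.
\item We show that these sets are at rest over many parabolic scales. Their capacity is small, so that a fluid with bounded dissipation cannot balance a force carried by them.
\end{itemize}
The second step is a concentration-cancellation property in the sense of DiPerna and Majda \cite{DM}. Kortum \cite{Kor} proved such a property for planar nematic flows by a different argument.

\subsection{Oseen-Frank free energy}

As in \cite{FRSZ}, the physical space is the flat torus $\Omega=(\R/2\pi\mathbb{Z})^3$. Given $k_1,k_2,k_3>0$, the elastic energy of a unit vector field is
\[
\frac12\int_\Omega \Big(k_1(\Div\vd)^2+k_2(\vd\cdot\curl\vd)^2+k_3|\vd\times\curl\vd|^2\Big)=\int_\Omega W(\vd,\nabla\vd).
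\]
Here, following \cite{HKL}, we have put $k_0=\min\{k_1,k_2,k_3\}$ and
\begin{equation}\label{W}
W(\vd,P)=\frac{k_0}2|P|^2+W_1(\vd,P),
\end{equation}
\[
2W_1(\vd,\nabla\vd)=(k_1-k_0)(\Div\vd)^2+(k_2-k_0)(\vd\cdot\curl\vd)^2+(k_3-k_0)|\vd\times\curl\vd|^2 .
\]
The saddle-splay term has zero integral and is omitted. We only use that $W_1$ is a nonnegative quadratic form in $P$ whose coefficients are smooth in $\vd$. After multiplying by a cut-off function equal to $1$ for $|\vd|\le2$, we may assume that these coefficients have compact support. The free energy density is $W-\vt\log\vt$, and the entropy is $1+\log\vt$.

The \emph{molecular field} $\vh$ and the vector field $\vf$ are defined by
\begin{equation}\label{h}
\vh=(\mathbb{I}-\vd\otimes\vd)(\Div W_P-W_\vd),\qquad \vf=(\nabla\vd)^t\vh,\quad\mbox{that is,}\quad f_i=\partial_i\vd\cdot\vh .
\end{equation}
Wherever $\vd$ is of class $W^{2,2}$, we have
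\begin{equation}\label{eri}
\vf=\Div\big((\nabla\vd)^tW_P\big)-\nabla W .
\end{equation}
Thus $-\vf$ is the \emph{elastic force}: it is the divergence of the Ericksen stress, up to a gradient that goes into the pressure.

\subsection{Constitutive relations}

Let $A$ and $\omega$ be the symmetric and skew parts of $\nabla\vu=(\partial_ju_i)$. We set
\begin{align*}
\vc{S}\nabla\vu&=\omega\vd+\xi\big(A\vd-(\vd\cdot A\vd)\vd\big),\\
\VV A&=\nu_0A+\nu_1(\vd\cdot A\vd)\,\vd\otimes\vd+\nu_2(A\vd\otimes\vd+\vd\otimes A\vd).
\end{align*}
The \emph{Leslie stress} and the \emph{dissipation} are
\begin{equation}\label{sigma}
\sigma=\VV A-\vc{S}^*\vh,\qquad \DD=\VV A:A+\Gamma|\vh|^2,
\end{equation}
where $\vc{S}^*$ is the adjoint of the linear map $\vc{S}$. For $\vh\perp\vd$, we have
$\vc{S}^*\vh=\frac{1+\xi}2\vh\otimes\vd-\frac{1-\xi}2\vd\otimes\vh$.
This is the general Leslie stress under Parodi's relation. In terms of the Leslie coefficients, with $\gamma_1=\alpha_3-\alpha_2$ and $\gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3$,
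\[
\Gamma=\frac1{\gamma_1},\quad \xi=-\frac{\gamma_2}{\gamma_1},\quad \nu_0=\alpha_4,\quad \nu_1=\alpha_1+\frac{\gamma_2^2}{\gamma_1},\quad 2\nu_2=\alpha_5+\alpha_6-\frac{\gamma_2^2}{\gamma_1}.
\]

We suppose that $\xi,\Gamma,\nu_0,\nu_1,\nu_2$ are bounded continuous functions of $\vt>0$, and that the heat conductivity $\KK(\vt,\vd)$ is a bounded continuous symmetric matrix. Moreover, there is $c>0$ such that
\begin{equation}\label{coer}
\Gamma\ge c,\qquad \KK\ge c\,\mathbb{I},\qquad \VV A:A\ge c|A|^2
\end{equation}
for all $\vt>0$, $|\vd|=1$, and all symmetric traceless $A$.

\subsection{Evolutionary system}

The resulting equations are the following.

\medskip
\centerline{\textsc{Incompressibility and momentum equation:}}
\begin{equation}\label{e1}
\Div\vu=0,\qquad \partial_t\vu+\Div(\vu\otimes\vu)+\nabla p=\Div\sigma-\vf;
\end{equation}
\centerline{\textsc{Director equation:}}
\begin{equation}\label{e2}
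\partial_t\vd+\vu\cdot\nabla\vd-\vc{S}\nabla\vu=\Gamma\vh;
\end{equation}
\centerline{\textsc{Heat equation:}}
\begin{equation}\label{e3}
\partial_t\vt+\vu\cdot\nabla\vt-\Div(\KK\nabla\vt)=\DD .
\end{equation}
They are completed by the constraint $|\vd|=1$ and by the initial conditions
\begin{equation}\label{e4}
\vu(0,\cdot)=\vu_0,\qquad \vd(0,\cdot)=\vd_0,\qquad \vt(0,\cdot)=\vt_0 .
\end{equation}

The existence theorem is stated in Section \ref{m}. Section \ref{a} collects the formal {\it a priori} bounds, and Section \ref{p} introduces the approximate problems. The small energy estimate is proved in Section \ref{s}. In Section \ref{c} we pass to the limit, the main point being the convergence of the elastic force.

\section{Weak solutions, main result}
\label{m}

\subsection{Weak solutions}
\label{ws}

We write $\iint$ for the integral over $(0,T)\times\Omega$. A triple $(\vu,\vd,\vt)$ is a \emph{weak solution} of (\ref{e1}--\ref{e4}) in $(0,T)\times\Omega$ if
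\[
\vu\in L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2}),\qquad \vd\in L^\infty(0,T;W^{1,2})\cap C([0,T];L^2),
\]
\[
\vt\in L^\infty(0,T;L^1),\qquad \log\vt\in L^2(0,T;W^{1,2}),\qquad \Div\vu=0,\qquad |\vd|=1,
\]
and if the following conditions hold.

There is $\vh\in L^2((0,T)\times\Omega;\R^3)$ with $\vh\cdot\vd=0$ such that, for a.a.\ $t$ and all $\varphi\in C^\infty(\Omega;\R^3)$,
\begin{equation}\label{w1}
\int_\Omega\vh\cdot(\varphi\times\vd)=\mathcal{L}(\vd;\varphi):=-\int_\Omega\Big(W_P(\vd,\nabla\vd):\nabla(\varphi\times\vd)+W_\vd(\vd,\nabla\vd)\cdot(\varphi\times\vd)\Big).
\end{equation}
This is the weak form of \eqref{h}, and it determines $\vh$ uniquely in terms of $\vd$. Equation \eqref{e2} holds a.e., and $\vd(0,\cdot)=\vd_0$. The momentum equation holds in the form
\begin{equation}\label{w2}
\iint\Big(\vu\cdot\partial_t\varphi+(\vu\otimes\vu-\sigma):\nabla\varphi-(\nabla\vd)^t\vh\cdot\varphi\Big)=-\int_\Omega\vu_0\cdot\varphi(0,\cdot)
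\end{equation}
for all solenoidal $\varphi\in C_c^\infty([0,T)\times\Omega;\R^3)$.

Finally, \eqref{e3} is replaced by two conditions. The first is the \emph{entropy inequality}
\begin{multline}\label{w3}
\iint\Big(\log\vt\,(\partial_t\varphi+\vu\cdot\nabla\varphi)-\KK\nabla\log\vt\cdot\nabla\varphi\Big)\\
+\iint\Big(\frac{\DD}{\vt}+\KK\nabla\log\vt\cdot\nabla\log\vt\Big)\varphi\le-\int_\Omega\log\vt_0\,\varphi(0,\cdot)
\end{multline}
for all nonnegative $\varphi\in C_c^\infty([0,T)\times\Omega)$. The second is the \emph{total energy inequality}
\begin{equation}\label{w4}
E(t)+\int_\Omega\vt(t,\cdot)\le E_0+\int_\Omega\vt_0\quad\mbox{for a.a. }t,\qquad E=\int_\Omega\Big(\frac12|\vu|^2+W(\vd,\nabla\vd)\Big),
\end{equation}
where $E_0$ is the value of $E$ at $(\vu_0,\vd_0)$. The use of an integrated inequality in place of the local energy balance follows \cite{Fei}.

\subsection{Main result}

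\begin{Theorem}\label{main}
Let $k_1,k_2,k_3$ be arbitrary positive constants, and let the transport coefficients be bounded, continuous, and satisfy \eqref{coer}. Assume that
\[
\vu_0\in L^2(\Omega;\R^3),\quad \Div\vu_0=0,\qquad \vd_0\in W^{1,2}(\Omega;\mathbb{S}^2),\qquad \vt_0\in L^1(\Omega),\quad \vt_0\ge\underline\vt>0 .
\]
Then there is a triple $(\vu,\vd,\vt)$ that is a weak solution of {\rm(\ref{e1}--\ref{e4})} in $(0,T)\times\Omega$ for every $T>0$. It satisfies $\vt\ge\underline\vt$ and
\begin{equation}\label{mech}
E(t)+\int_0^t\!\int_\Omega\DD\le E_0\quad\mbox{for a.a. }t>0 .
\end{equation}
Moreover, for a.a.\ $t>0$ there is a closed set $\Sigma_t$ with $\Hs(\Sigma_t)<\infty$ such that $\vd(t,\cdot)\in W^{2,2}_{\rm loc}(\Omega\setminus\Sigma_t)$.
\end{Theorem}

If the coefficients do not depend on $\vt$, we obtain global weak solutions of the isothermal system (\ref{e1}--\ref{e2}) with the energy inequality \eqref{mech}.

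\begin{Remark}
The elastic force enters \eqref{w2} as the integrable function $-(\nabla\vd)^t\vh$. By the last assertion of the theorem, identity \eqref{eri} holds outside $\Sigma_t$. We do not prove that it holds across $\Sigma_t$, and hence we do not obtain the version of \eqref{w2} in which the Ericksen stress is tested against $\nabla\varphi$, as in \cite{LW}. That would require $\vd(t,\cdot)$ to be stationary under inner variations, a property that can be lost in weak limits even for harmonic maps \cite{DLL}. Similarly, we do not claim equality in \eqref{w4}.
\end{Remark}

The remaining sections contain the proof of Theorem \ref{main}.

\section{A priori bounds}
\label{a}

In this section the solution is supposed to be smooth.

\subsection{Energy bounds}

We multiply \eqref{e1} by $\vu$ and \eqref{e2} by $-\vh$. The coupling terms cancel, because $\vf\cdot\vu=\vh\cdot(\vu\cdot\nabla\vd)$ and $\vc{S}^*\vh:\nabla\vu=\vh\cdot\vc{S}\nabla\vu$. Hence
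\begin{equation}\label{a1}
\frac{{\rm d}E}{{\rm d}t}+\int_\Omega\DD=0 .
\end{equation}
This controls $\vu$ and $\nabla\vd$ in $L^\infty(0,T;L^2)$, and $\nabla\vu$ and $\vh$ in $L^2((0,T)\times\Omega)$. The force $\vf$ is only bounded in $L^2(0,T;L^1)$.

\subsection{Entropy bounds}

By \eqref{e3} and \eqref{a1}, the temperature is bounded below, and it is bounded in $L^\infty(0,T;L^1)$. Division of \eqref{e3} by $\vt$ gives equality in \eqref{w3}, and thus a bound on $\nabla\log\vt$ in $L^2$.

Conversely, for a smooth weak solution, \eqref{w3} yields \eqref{e3} with the sign $\ge$, together with $\vt(0,\cdot)\ge\vt_0$. By \eqref{w4} and \eqref{a1}, both are equalities. Smooth weak solutions are therefore classical.

\section{Approximate problems}
\label{p}

\subsection{The approximate energy}

We penalize the constraint by the singular potential
\[
V(\vd)=-\log(2-|\vd|^2)+1-|\vd|^2\quad\mbox{for }|\vd|<\sqrt2,\qquad V(\vd)=\infty\quad\mbox{otherwise}.
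\]
Like the potential of Ball and Majumdar \cite{BM}, it is a quadratic perturbation of a convex function with bounded domain. With $w=|\vd|^2-1$, we have
\begin{equation}\label{V}
V'(\vd)=\frac{2w}{1-w}\,\vd,\qquad \frac{w^2}8\le V\le C(1+|V'|),\qquad V\le C|V'|^2\ \mbox{ near }\mathbb{S}^2 .
\end{equation}
For $m\ge2$, let $V_m$ be obtained by replacing $s\mapsto-\log(2-s)$ with its tangent line for $s\ge2-1/m$. Then $0\le V_m\nearrow V$, the map $V_m'$ is Lipschitz, and $|V_m'|\le|V'|$ where $V<\infty$. By convexity, for $\vd\in W^{1,2}$,
\begin{equation}\label{Vm}
\nabla\big(V_m'(\vd)\big):\nabla\vd\ge-2w^-|\nabla\vd|^2,\qquad w^-=\max\{-w,0\}\le1 .
\end{equation}

We also switch off the anisotropy at large gradients, logarithmically slowly. Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $(-\infty,1/2]$ and $\psi=0$ on $[1,\infty)$. Put
\[
\psi_\ep(s)=\psi\Big(\frac{\log s}{|\log\ep|}\Big),\qquad W^\ep(\vd,P)=\frac{k_0}2|P|^2+\psi_\ep(|P|)\,W_1(\vd,P).
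\]
Then $W^\ep\le W$, with equality for $|P|\le\ep^{-1/2}$. Since $\psi_\ep'\le0$ and $|s\psi_\ep'|+|s^2\psi_\ep''|\le C/|\log\ep|$, we have, for all small $\ep$,
\begin{equation}\label{We}
\frac{k_0}2\,\mathbb{I}\le W^\ep_{PP}\le C\,\mathbb{I},\qquad P:W^\ep_P\le2W^\ep,\qquad |W^\ep_\vd|+|P|\,|W^\ep_{P\vd}|\le C|P|\min\{|P|,\ep^{-1}\}.
\end{equation}

Let $\Ae$ be the set of all $\vd\in W^{2,2}(\Omega;\R^3)$ with $|\vd|<\sqrt2$ a.e.\ and $V'(\vd)\in L^2$. For $\vd\in\Ae$ we write
\begin{equation}\label{he}
e=W^\ep(\vd,\nabla\vd)+\ep^{-2}V(\vd),\qquad \vh=\Div W^\ep_P-W^\ep_\vd-\ep^{-2}V'(\vd),\qquad \vf=(\nabla\vd)^t\vh .
\end{equation}
Both $e$ and $\vh$ belong to $L^2$, and
\begin{equation}\label{Vp}
\ep^{-2}|V'(\vd)|\le C\big(|\vh|+|\nabla^2\vd|+|\nabla\vd|^2\big).
\end{equation}
Since $V_m'(\vd)\to V'(\vd)$ in $L^2$, the chain rule applies to $V(\vd)$. Hence the tensor $\TT=e\,\mathbb{I}-(\nabla\vd)^tW^\ep_P$ belongs to $W^{1,1}$ and, by \eqref{We},
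\begin{equation}\label{T}
\Div\TT=-\vf,\qquad |\TT|\le Ce,\qquad \tr\TT\ge e .
\end{equation}

The following lemma is a local form of the convexity estimate in \cite[Section 3.3]{FRSZ}.

\begin{Lemma}\label{conv}
For $\vd\in\Ae$ and $\zeta\in C^\infty(\Omega)$,
\begin{equation}\label{H2a}
\int_\Omega\zeta^2|\nabla^2\vd|^2\le C\int_\Omega\Big(\zeta^2|\vh|^2+(\ep^{-2}\zeta^2+|\nabla\zeta|^2)|\nabla\vd|^2\Big).
\end{equation}
If $|\vd|\ge1/2$ on $\supp\zeta$, then also
\begin{equation}\label{H2b}
\int_\Omega\zeta^2|\nabla^2\vd|^2\le C\int_\Omega\Big(\zeta^2|\vh|^2+\zeta^2|\nabla\vd|^4+|\nabla\zeta|^2|\nabla\vd|^2\Big).
\end{equation}
The constants are independent of $\ep$.
\end{Lemma}

\begin{proof}
Multiply the formula for $\vh$ by $\partial_k(\zeta^2\partial_k\vd)$, sum over $k$, and integrate. After two integrations by parts, the leading term becomes $\int\partial_kW^\ep_P:\nabla(\zeta^2\partial_k\vd)$. For the potential term we use \eqref{Vm} and let $m\to\infty$. By \eqref{We} and Young's inequality,
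\[
\int\zeta^2|\nabla^2\vd|^2\le C\int\Big(\zeta^2|\vh|^2+\Big[\zeta^2\min\{|\nabla\vd|,\ep^{-1}\}^2+\zeta^2\ep^{-2}w^-+|\nabla\zeta|^2\Big]|\nabla\vd|^2\Big).
\]
This gives \eqref{H2a}. If $|\vd|\ge1/2$, then $w^-\le2|V'(\vd)|$, and \eqref{H2b} follows from \eqref{Vp} and Young's inequality.
\end{proof}

\subsection{Existence of approximate solutions}

We extend the coefficients to all $\vd\in\R^3$. With $\beta=\min\{|\vd|,1\}$, replace $\vc{S}$ by $\beta\,\vc{S}(\vt,\vd/|\vd|)$ and $\VV$ by $\beta\,\VV(\vt,\vd/|\vd|)+(1-\beta)\,{\rm Id}$, and treat $\KK$ like $\VV$. The extensions are bounded and continuous, and they satisfy \eqref{coer}.

The approximate problem consists of \eqref{e1} and \eqref{e2}, with $\vh$ and $\vf$ given by \eqref{he}, and of
\begin{equation}\label{heat}
\partial_t\vt+[\vu]_\ep\cdot\nabla\vt-\Div(\KK\nabla\vt)=\min\{\DD,\ep^{-1}\}.
\end{equation}
Here $[\vu]_\ep$ is a mollification in $x$. The data are $\vu_0$, $\vd_0$, and $\vt=\min\{\vt_0,\ep^{-1}\}$ for $t\le0$, where $\ep^{-1}\ge\underline\vt$. All transport coefficients are evaluated at the delayed temperature $\vt(t-\ep,x)$.

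\begin{Proposition}\label{ex}
For small $\ep$, the approximate problem has a global distributional solution such that $\vd(t,\cdot)\in\Ae$ for a.a.\ $t$, $\vt\ge\underline\vt$, and, for all $t$,
\begin{equation}\label{en}
\int_\Omega\Big(\frac12|\vu|^2+e\Big)(t)+\int_0^t\!\int_\Omega\DD\le E_0,\qquad \int_\Omega\vt(t)\le\int_\Omega\vt_0+\int_0^t\!\int_\Omega\DD .
\end{equation}
\end{Proposition}

\begin{proof}
We work successively on the intervals $(k\ep,(k+1)\ep)$. On each of them the delayed temperature is a known measurable function, and the initial state has finite energy.

Replace $V$ by $V_m$. Project \eqref{e2} and the formula for $\vh$ onto the trigonometric polynomials of order $N$, and project \eqref{e1} onto the solenoidal ones. The resulting ordinary differential equations satisfy the analogue of \eqref{a1}, so they are solvable on the whole interval. Since $\Delta\vd$ is an admissible test function, the proof of \eqref{H2a} with $\zeta=1$ bounds $\vd$ in $L^2(W^{2,2})$. The equations then bound $\partial_t\vd$ in $L^2(W^{-1,2})$ and $\partial_t\vu$ in $L^2(W^{-3,2})$.

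By the Aubin-Lions lemma \cite{Sim}, along a subsequence $N\to\infty$, the fields $\vu$ and $\nabla\vd$ converge strongly in $L^2(L^2)$, $\vd$ converges in $C(L^2)$, and $\vu$ converges in $C_{\rm weak}(L^2)$. Moreover, $\vh$ and $\nabla\vu$ converge weakly in $L^2(L^2)$. This suffices to pass to the limit in the equations and, since $W^\ep$ is convex in $P$, in the energy inequality at every time.

As $V_m\le V$, the resulting bounds are independent of $m$. By the formula for $\vh$ and \eqref{We}, $V_m'(\vd_m)$ is bounded in $L^2(L^2)$ as well. We let $m\to\infty$ in the same way. Fatou's lemma shows that $V(\vd)\in L^\infty(L^1)$. Therefore $|\vd|<\sqrt2$ a.e., and $V_m'(\vd_m)\to V'(\vd)$ a.e.\ and weakly in $L^2$. Adding the energy inequalities on successive intervals, and using $V(\vd_0)=0$ and $W^\ep\le W$, we get the first part of \eqref{en}.

Once $\vu$ and $\vd$ are known, \eqref{heat} is a linear parabolic equation with bounded coefficients and data. It has a solution in $L^2(W^{1,2})\cap W^{1,2}(W^{-1,2})$. Testing by $(\vt-\underline\vt)^-$ and by $1$ gives the remaining assertions.
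\end{proof}

\subsection{Uniform bounds}

Fix $T$ and put $q=1+e+|\vh|^2+|\nabla\vu|^2+|\vu|^{10/3}$. By \eqref{en}, Korn's inequality, interpolation, and \eqref{e2},
\begin{equation}\label{q}
\iint q\le C,\qquad |\vf|\le Cq,\qquad |\sigma|\le Cq^{1/2},\qquad |\partial_t\vd|+|\vu|\,|\nabla\vu|\le Cq^{4/5},
\end{equation}
uniformly in $\ep$. Since $\vt\ge\underline\vt$, we may divide \eqref{heat} by $\vt$:
\begin{equation}\label{ent}
\partial_t\log\vt+\Div\big([\vu]_\ep\log\vt-\KK\nabla\log\vt\big)=\frac{\min\{\DD,\ep^{-1}\}}{\vt}+\KK\nabla\log\vt\cdot\nabla\log\vt .
\end{equation}
By \eqref{en}, $\log\vt$ is bounded in $L^\infty(0,T;L^p)$ for every $p<\infty$. Integration of \eqref{ent} shows that its right-hand side is bounded in $L^1$. Thus $\log\vt$ is bounded in $L^2(0,T;W^{1,2})$, and $\partial_t\log\vt$ is bounded in $L^1(0,T;W^{-2,2})$.

\section{Bounds at a fixed time}
\label{s}

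In this section $\vd\in\Ae$, all balls have radius at most $1$, and the constants depend only on $k_1,k_2,k_3$. We use two classical facts. A compact subset of $\R^3$ with finite $\Hs$ measure has zero $W^{1,2}$-capacity \cite[Section 4.7]{EG}. A continuum, that is, a compact connected set, with finite $\Hs$ measure is a Lipschitz image of an interval \cite{AO}.

\subsection{Sets of small content}

Let $\tau(F)$ be the infimum of $\sum r_i$ over the countable coverings of $F$ by balls of radii $r_i$.

\begin{Lemma}\label{cont}
There is $\gamma\in(0,1/4]$ such that, for every Borel set $F\subset\Omega$,
\[
\int_F|\vf|\le C\,\tau(F)^\gamma\,\mathcal{E},\qquad\mbox{where }\ \mathcal{E}=\int_\Omega(e+|\vh|^2).
\]
\end{Lemma}

\begin{proof}
It suffices to treat a finite union of balls with total radius $\tau<1$. We use the ball construction of Jerrard and Sandier \cite{Jer,San}: all radii are multiplied by $\exp(s)$, and two balls that meet are replaced by one ball that contains both and whose radius is the sum of theirs. For $0\le s\le|\log\tau|$, this gives disjoint balls of total radius $\tau\exp(s)$ whose union increases with $s$. Let $m(s)$ be the integral of $e$ over this union.

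Testing \eqref{T} by $y-x$ on $B_r(x)$ gives
\[
\int_{B_r}e\le Cr\int_{\partial B_r}e+r\int_{B_r}|\vf| .
\]
Hence $2\gamma m\le m'+C\tau\exp(s)\,\mathcal{E}$ for a.a.\ $s$, with some $\gamma\in(0,1/4]$. Since $m$ is nondecreasing and $m\le\mathcal{E}$, integration yields $m(0)\le C\tau^{2\gamma}\mathcal{E}$. We conclude by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Small energy at all scales}

A ball $B_\rho(y)$ is called a \emph{core} if $\int_{B_\rho(y)}e>\eta_*\rho$, where $\eta_*$ is fixed by the next lemma.

\begin{Lemma}\label{cond}
There is $\eta_*>0$ with the following property. If $B_r(x)$ contains no core and $r\int_{B_r(x)}|\vh|^2\le\eta_*$, then
\begin{equation}\label{lin}
\int_{B_{r/16}(x)}|\nabla^2\vd|^2\le C\int_{B_r(x)}\big(|\vh|^2+r^{-2}e\big).
\end{equation}
\end{Lemma}

\begin{proof}
For $r<4\ep$ this follows from \eqref{H2a}. Let $r\ge4\ep$ and $y\in B_{r/2}(x)$. By \eqref{H2a} on $B_{2\ep}(y)$ and the embedding $W^{2,2}\subset C^{1/2}$, the oscillation of $\vd$ on $B_\ep(y)$ is at most $C\eta_*^{1/2}$. The mean value of $V(\vd)$ on this ball is at most $C\eta_*$. Hence $|\vd|\ge1/2$ in $B_{r/2}(x)$ if $\eta_*$ is small.

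We claim that
\begin{equation}\label{ind}
\rho\int_{B_\rho(y)}|\nabla^2\vd|^2\le1\qquad\mbox{whenever }B_{4\rho}(y)\subset B_{r/2}(x).
\end{equation}
This is true for small $\rho$, since $\vd\in W^{2,2}$. Suppose it is true for the radius $\rho/2$. A covering of $B_{2\rho}(y)$ gives $\rho\int_{B_{2\rho}(y)}|\nabla^2\vd|^2\le C$. The inequality $\|g\|_{L^4}^4\le C\|g\|_{L^2}\|g\|_{W^{1,2}}^3$ on the unit ball then gives, after scaling, $\rho\int_{B_{2\rho}(y)}|\nabla\vd|^4\le C\eta_*^{1/2}$. By \eqref{H2b}, the left-hand side of \eqref{ind} is at most $C\eta_*^{1/2}\le1$. The claim follows by induction.

In particular, $\|\nabla\vd\|^2_{L^6(B_{r/8}(x))}\le C/r$. For $\zeta$ supported in $B_{r/8}(x)$, we obtain
\[
\int\zeta^2|\nabla\vd|^4\le Cr^{-1}\|\zeta\nabla\vd\|_{L^3}^2\le Cr^{-1}\|\zeta\nabla\vd\|_{L^2}\|\nabla(\zeta\nabla\vd)\|_{L^2}.
\]
Inserting this in \eqref{H2b} and using Young's inequality, we get \eqref{lin}.
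\end{proof}

\subsection{Small energy at one scale}

The next proposition takes the place of the monotonicity formula. Its proof studies a defect measure, as Lin \cite{Lin} does for harmonic maps. Here, however, the lower bounds on the density come from the choice of a smallest counterexample.

\begin{Proposition}\label{reg}
There are $\eta_0\in(0,\eta_*)$ and $\ep_0>0$ such that, if $\ep\le\ep_0$, $\vd\in\Ae$, and
\[
\frac1r\int_{B_r(x)}e+r\int_{B_r(x)}|\vh|^2\le\eta_0,
\]
then $B_{r/2}(x)$ contains no core.
\end{Proposition}

\begin{proof}
Suppose not. Then there are $\ep_n\to0$, $\eta_n\to0$, $\vd_n\in\mathcal{A}_{\ep_n}$, and balls $B^n$ on which the quantity in the hypothesis is at most $\eta_n^2$, while the concentric ball of half the radius contains a core. We pass to subsequences without mention.

\medskip
\noindent\emph{Step 1: A smallest counterexample.} Writing $y=(y',y_3)$, put
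\[
Z=\{|y'|<10,\ |y_3|<1\},\qquad Z_\pm=\{|y'|<1,\ 1/8<\pm y_3<3/8\}.
\]
A \emph{test set} $U$ of \emph{size} $s$ and \emph{length} $L(U)$ is a subset of $B^n$ of one of the following two kinds.
\begin{itemize}
\item A ball $B_s(x)$ such that $B_{s/2}(x)$ contains a core. In this case $L(U)=s/4$.
\item A cylinder $x+sOZ$, $O\in SO(3)$, such that each of the two sets $x+sOZ_\pm$ contains a core. In this case $L(U)=2s$.
\end{itemize}
We call $U$ \emph{light} if $\int_Ue_n\le\eta_nL(U)$. For large $n$, the ball $B^n$ is light. Since $e_n\in L^2$, the radii of cores, and hence the sizes of test sets, have a positive lower bound for each $n$. We can therefore choose a light test set $x_n+s_nO_nU$ such that no test set of size at most $s_n/2$ is light. We may assume that $U=B_1$ for all $n$ or $U=Z$ for all $n$, and that $O_n\to O$.

We use the variable $y\in U$, where $x=x_n+s_nO_ny$, and we regard $\vd_n$, cores and test sets as living in $U$. Put
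\[
\mu_n=\eta_n^{-1}s_n^2e_n\,{\rm d}y,\qquad \widetilde\TT_n=\eta_n^{-1}s_n^2\,O_n^t\TT_nO_n\,{\rm d}y,\qquad \vv_n=\eta_n^{-1/2}(\vd_n-\vc{c}_n),\qquad\lambda_n=s_n/\ep_n,
\]
where $\vc{c}_n$ is the mean value of $\vd_n$ over $U$. Then
\begin{equation}\label{min}
\mu_n(U)\le L(U)\in\{1/4,\,2\},\qquad \mu_n(U')>L(U')\ \mbox{ for test sets }U'\subset U\mbox{ of size at most }1/2 .
\end{equation}
Moreover, $\|s_n^2\vh_n\|_{L^2(U)}\le\eta_n$, so that $\|\Div\widetilde\TT_n\|_{L^1(U)}\le C\eta_n^{1/2}$. We may assume that $\mu_n\rightharpoonup\mu$ and $\widetilde\TT_n\rightharpoonup\widetilde\TT$ as measures in $U$, that $\vv_n\rightharpoonup\vv$ in $W^{1,2}(U)$, and that $\vc{c}_n\to\vc{c}$. By \eqref{T},
\[
\mu(U)\le L(U),\qquad \Div\widetilde\TT=0,\qquad |\widetilde\TT|\le C\mu,\qquad \tr\widetilde\TT\ge\mu .
\]

The cores contained in $U$ have radii at most $2\eta_n/\eta_*\to0$. The closures of the sets of their centres converge in the Hausdorff distance. Let $\Sigma$ be the intersection of the limit with $U$. If $U=B_1$, then $\Sigma$ meets $\overline{B_{1/2}}$. If $U=Z$, then there are points $y^\pm\in\Sigma\cap\overline{Z_\pm}$. By \eqref{min},
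\begin{equation}\label{low}
\mu\big(\overline{B_s(y)}\big)\ge s/4\qquad\mbox{for all }y\in\Sigma\mbox{ and all small }s .
\end{equation}
By Vitali's covering lemma, $\Hs(\Sigma)<\infty$.

\medskip
\noindent\emph{Step 2: The stress carried by $\Sigma$.} We first check that $\lambda_n\to\infty$. If $\lambda_n$ were bounded, then \eqref{H2a} would bound $\vv_n$ in $W^{2,2}_{\rm loc}(U)$. By \eqref{V} and \eqref{Vp}, $s_n^2e_n$ would be bounded in $L^2_{\rm loc}(U)$. As it tends to $0$ in $L^1$, it would tend to $0$ in $L^{3/2}_{\rm loc}(U)$. By H\"older's inequality, this excludes cores near a point of $\Sigma$, a contradiction.

Consequently, $\eta_n^{-1/2}(|\vd_n|^2-1)\to0$ in $L^2(U)$. This implies $|\vc{c}|=1$ and, after differentiation, $\nabla(\vc{c}\cdot\vv)=0$. As $\vv$ has zero mean, it takes values in the plane $\vc{c}^\perp$.

A compact subset of $U\setminus\Sigma$ contains no core for large $n$. By Lemma \ref{cond}, $\vv_n$ is bounded in $W^{2,2}_{\rm loc}(U\setminus\Sigma)$. Hence, locally in $U\setminus\Sigma$, we have $\nabla\vv_n\to\nabla\vv$ in $L^2$ and $\vd_n\to\vc{c}$ uniformly. By \eqref{Vp}, the field $\vc{g}_n=\eta_n^{-1/2}\lambda_n^2V'(\vd_n)$ is bounded in $L^2_{\rm loc}(U\setminus\Sigma)$. By \eqref{V}, its weak limit is parallel to $\vc{c}$, and
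\[
\eta_n^{-1}\lambda_n^2V(\vd_n)\le C\lambda_n^{-2}|\vc{g}_n|^2\to0\quad\mbox{in }L^1_{\rm loc}(U\setminus\Sigma).
\]
The elastic part of $\mu_n$ has the density $\Phi_n(\vd_n,\nabla\vv_n)$, where
\[
\Phi_n(\vc{z},P)=\frac{k_0}2|P|^2+\psi_{\ep_n}\big(\eta_n^{1/2}s_n^{-1}|P|\big)\,W_1(\vc{z},PO_n^t).
\]
Since $|s\psi_\ep'(s)|\le C/|\log\ep|$, the functions $\Phi_n$ and $\partial_P\Phi_n$ converge locally uniformly. At $\vc{z}=\vc{c}$, the limit is the positive definite quadratic form $\Phi(P)=\frac{k_0}2|P|^2+\psi_0W_1(\vc{c},PO^t)$, with a constant $\psi_0\in[0,1]$. By \eqref{he} and \eqref{We},
\[
\Div\partial_P\Phi_n(\vd_n,\nabla\vv_n)-\vc{g}_n\to0\quad\mbox{in }L^1(U).
\]
Thus $\int\Phi'(\nabla\vv):\nabla\varphi=0$ for all $\varphi\in C_c^\infty(U\setminus\Sigma;\vc{c}^\perp)$. Since $\Sigma$ has zero capacity, the same holds for all $\varphi\in C_c^\infty(U;\vc{c}^\perp)$. This is an elliptic system with constant coefficients. Hence $\vv$ is smooth in $U$, and the tensor $\Phi(\nabla\vv)\mathbb{I}-(\nabla\vv)^t\Phi'(\nabla\vv)$ is divergence free in $U$.

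Outside $\Sigma$, this tensor coincides with $\widetilde\TT$, and $\mu=\Phi(\nabla\vv)\,{\rm d}y$. The restrictions $\mu_\Sigma$ and $\TT_\Sigma$ of $\mu$ and $\widetilde\TT$ to $\Sigma$ therefore satisfy
\begin{equation}\label{TS}
\Div\TT_\Sigma=0,\qquad|\TT_\Sigma|\le C\mu_\Sigma,\qquad\tr\TT_\Sigma\ge\mu_\Sigma,\qquad\supp\mu_\Sigma=\Sigma .
\end{equation}
The last property follows from \eqref{low}.\medskip
\noindent\emph{Step 3: $\Sigma$ has no free ends.} We claim the following.
\begin{quote}
(N)\quad If an open set $G\Subset U$ meets $\Sigma$, then $\Sigma\cap\partial G$ has at least two points.
\end{quote}
Otherwise $\Sigma\cap\partial G\subset\{y_0\}$ for some $y_0\in\partial G$. Let $\zeta$ be smooth, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. The field $1_G(y)\,\zeta(|y-y_0|/\delta)\,(y-y_0)$ has compact support and is smooth near $\Sigma$, so it can be used to test \eqref{TS}. We get
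\[
\mu_\Sigma\big(G\setminus B_{2\delta}(y_0)\big)\le C\mu_\Sigma\big(B_{2\delta}(y_0)\setminus B_\delta(y_0)\big)\to0\quad\mbox{as }\delta\to0 .
\]
Hence $\mu_\Sigma(G)=0$, contrary to \eqref{TS}.

Next, let $F\subset U$ be compact, and let $\mathcal{C}$ be a component of $\Sigma\cap F$ that meets the interior of $F$. Then:
\begin{quote}
(N$'$)\quad $\mathcal{C}$ meets $\partial F$. If $\Sigma\cap\partial F$ is finite, then $\mathcal{C}\cap\partial F$ has at least two points.
\end{quote}
Indeed, $\mathcal{C}$ is the intersection of the open and closed subsets of $\Sigma\cap F$ that contain it. If (N$'$) failed, one of these subsets would meet $\partial F$ in at most one point. A small open neighbourhood of it, intersected with the interior of $F$, would violate (N).

\medskip
\noindent\emph{Step 4: The length of $\Sigma$.} By (N$'$) and $\Hs(\Sigma)<\infty$, the set $\Sigma$ is a countable union of continua of finite length, and hence of Lipschitz curves. At $\Hs$-a.e.\ $y\in\Sigma$, one of these curves passes through $y$ with a nonzero derivative $\vc{t}$, and
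\[
s^{-1}\mu(y+s\,\cdot)\rightharpoonup\Theta(y)\,\Hs|_{\R\vc{t}}\quad\mbox{as }s\to0 .
\]
Here $\Theta$ is the density of the absolutely continuous part of $\mu$ with respect to $\Hs|_\Sigma$, see \cite[Theorems 2.22 and 2.83]{AFP}.

Choose a rotation $O'$ that maps the vertical axis to $\R\vc{t}$. For small $s$, the curve meets both open sets $y+sO'Z_\pm$. Thus $y+sO'Z$ is a test set for all large $n$, and \eqref{min} gives $\mu(y+sO'\overline Z)\ge2s$. It follows that $\Theta\ge1$, and therefore
\begin{equation}\label{len}
\Hs(\Sigma)\le\mu(U)\le L(U).
\end{equation}

\medskip
\noindent\emph{Step 5: Conclusion.} If $U=B_1$, take $y\in\Sigma\cap\overline{B_{1/2}}$. By (N), $\Sigma$ meets $\partial B_s(y)$ for all $s<1/2$. Then $\Hs(\Sigma)\ge1/2$, which contradicts \eqref{len}.

Let $U=Z$, so that $\Hs(\Sigma)\le2$. There is $b\in(1,4)$ such that $\Sigma$ does not meet $\{|y'|=b\}$. Let $N(s)$ be the number of points of $\Sigma$ with $|y'|<b$ and $y_3=s$. Then $\int_{-1}^1N\le2$.

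Suppose that $N(s_0)=0$ for some $s_0\in(-1,1)$. By (N), we have $N(s)\ge2$ whenever $y^+_3$ or $y^-_3$ lies strictly between $s_0$ and $s$. The set of such $s\in(-1,1)$ has measure at least $5/4$ if $y_3^-<s_0<y_3^+$, and at least $9/8$ otherwise. Both cases contradict $\int N\le2$. Hence $N\ge1$ everywhere, and $N=1$ a.e.

Choose $s\in(3/4,1)$ with $N(s)=N(-s)=1$, and put $F=\{|y'|\le b,\ |y_3|\le s\}$. By (N$'$), the component $\mathcal{C}$ of $y^+$ in $\Sigma\cap F$ joins the planes $y_3=\pm s$. Since $N\ge1$, we have $\Hs(\Sigma\setminus F)\ge2-2s$, so that $\Hs(\mathcal{C})\le2s$. Thus $\mathcal{C}$ is a vertical segment through $y^+$.

Finally, consider the two cylinders $((y^+)',\pm\frac12)+\frac12Z$. They are disjoint and contained in $Z$. Since $\mathcal{C}\subset\Sigma$, they are test sets of size $1/2$ and length $1$ for large $n$. By \eqref{min}, each has $\mu_n$-measure greater than $1$, while $\mu_n(Z)\le2$. This contradiction completes the proof.
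\end{proof}

\subsection{Compactness of time slices}

Given $\Lambda\ge1$, we say that $\vd\in\Ae$ is \emph{$\Lambda$-good} if $\ep\le\ep_0$ and $\int_\Omega(e+|\vh|^2)\le\Lambda$. We put
\[
r_\Lambda=\min\Big\{1,\frac{\eta_0}{2\Lambda}\Big\},\qquad Y_r=\Big\{x\in\Omega\ \Big|\ \int_{B_r(x)}e>\frac{\eta_0r}2\Big\}.
\]

\begin{Corollary}\label{cor}
Let $\vd$ be $\Lambda$-good and $r\le r_\Lambda$. Then $Y_r$ can be covered by $C\Lambda/r$ balls of radius $r$. If $x\notin Y_r$, then
\begin{equation}\label{off}
r\int_{B_{r/32}(x)}|\nabla^2\vd|^2\le C,\qquad |\vd(y)-\vd(z)|\le C\Big(\frac{|y-z|}r\Big)^{1/2}\quad\mbox{for }y,z\in B_{r/32}(x).
\end{equation}
\end{Corollary}

\begin{proof}
A $2r$-separated subset of $Y_r$ has at most $2\Lambda/(\eta_0r)$ points. Estimate \eqref{off} follows from Proposition \ref{reg}, Lemma \ref{cond}, and the Sobolev embedding.
\end{proof}

\begin{Lemma}\label{slice}
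Let $\ep_n\to0$, let $\vd_n\in\mathcal{A}_{\ep_n}$ be $\Lambda$-good, and let $\vd_n\to\vd$ in $L^2(\Omega)$. Then $\vd\in W^{2,2}_{\rm loc}(\Omega\setminus\Sigma)$ for a closed set $\Sigma$ with $\Hs(\Sigma)\le C\Lambda$. Moreover, $\nabla\vd_n\to\nabla\vd$ in $L^1(\Omega)$, and
\[
\int_\Omega\vh_n\cdot(\varphi\times\vd_n)\to\mathcal{L}(\vd;\varphi)\qquad\mbox{for all }\varphi\in C^\infty(\Omega;\R^3).
\]
\end{Lemma}

\begin{proof}
It suffices to argue along a subsequence for which $e_n\,{\rm d}x\rightharpoonup\mu$ and $\vh_n\rightharpoonup\vh_*$ in $L^2$. The set
\[
\Sigma=\big\{x\ \big|\ \mu\big(\overline{B_r(x)}\big)\ge\eta_0r/2\ \mbox{ for all }r\le r_\Lambda\big\}
\]
is closed, and $\Hs(\Sigma)\le C\Lambda$. By \eqref{off}, $\vd_n$ is bounded in $W^{2,2}_{\rm loc}(\Omega\setminus\Sigma)$. Hence $\nabla\vd_n\to\nabla\vd$ in $L^2_{\rm loc}(\Omega\setminus\Sigma)$, and therefore in $L^1(\Omega)$.

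We test the formula for $\vh_n$ by $\varphi\times\vd_n$, which is orthogonal to $V'(\vd_n)$. If $\varphi$ vanishes near $\Sigma$, we obtain in the limit $\int\vh_*\cdot(\varphi\times\vd)=\mathcal{L}(\vd;\varphi)$. For general $\varphi$, we apply this to $(1-\zeta_k)\varphi$, where $0\le\zeta_k\le1$, $\zeta_k=1$ near $\Sigma$, and $\zeta_k\to0$ in $W^{1,2}$ and a.e. We then let $k\to\infty$.
\end{proof}

\section{Convergence to the limit system}
\label{c}

Let $(\vu_n,\vd_n,\vt_n)$ be the approximate solutions corresponding to a sequence $\ep_n\to0$. We use the bounds of Section \ref{p}, the Aubin-Lions lemma, and a diagonal argument. Along a subsequence, for every $T$,
\[
\vu_n\to\vu,\quad \log\vt_n\to\log\vt\quad\mbox{in }L^2((0,T)\times\Omega)\mbox{ and a.e.},\qquad \vd_n\to\vd\quad\mbox{in }C([0,T];L^2),
\]
\[
\nabla\vu_n\rightharpoonup\nabla\vu,\quad\nabla\log\vt_n\rightharpoonup\nabla\log\vt,\quad\vh_n\rightharpoonup\vh\quad\mbox{weakly in }L^2((0,T)\times\Omega).
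\]
By \eqref{V} and \eqref{en}, $|\vd|=1$. Since translations are continuous in $L^2$, the delayed temperatures converge to $\vt$ in measure. We may thus assume that all transport coefficients converge boundedly and a.e. Consequently, $\sigma_n\rightharpoonup\sigma$ in $L^2$, and \eqref{e2} holds in the limit. Its scalar product with $\vd$ shows that $\vh\cdot\vd=0$.

\subsection{The molecular field}

Let $\mathcal{G}_n^\Lambda$ be the set of $t\in(0,T)$ for which $\vd_n(t,\cdot)$ is $\Lambda$-good. By \eqref{q},
\begin{equation}\label{bad}
|(0,T)\setminus\mathcal{G}_n^\Lambda|\le C/\Lambda .
\end{equation}
For a fixed $\varphi$, put
\[
\Xi_n(t)=\|\nabla\vd_n(t)-\nabla\vd(t)\|_{L^1}+\Big|\int_\Omega\vh_n(t)\cdot(\varphi\times\vd_n(t))-\mathcal{L}(\vd(t);\varphi)\Big| .
\]
By Lemma \ref{slice}, $1_{\mathcal{G}_n^\Lambda}\Xi_n\to0$ a.e., for every $\Lambda$. In view of \eqref{bad}, $\Xi_n\to0$ in measure. Since $\Xi_n$ is bounded in $L^2(0,T)$, it tends to $0$ in $L^1(0,T)$. Taking $\varphi$ in a countable set that is dense in $C^1$, we obtain \eqref{w1}. We also find that, along a subsequence,
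\begin{equation}\label{ae}
\nabla\vd_n\to\nabla\vd\quad\mbox{a.e.}
\end{equation}

By Fatou's lemma, $\liminf_n\int_\Omega(e_n+|\vh_n|^2)(t)<\infty$ for a.a.\ $t$. For such $t$, Lemma \ref{slice} provides the set $\Sigma_t$ of Theorem \ref{main}.

\subsection{The elastic force}

\begin{Proposition}\label{force}
For every $\varphi\in C_c^\infty((0,T)\times\Omega;\R^3)$,
\[
\iint\vf_n\cdot\varphi\to\iint(\nabla\vd)^t\vh\cdot\varphi .
\]
\end{Proposition}

\begin{proof}
We fix large numbers $\Lambda$ and $K$, and then a number $R_0>0$ that is small in terms of $\Lambda$, $K$, $\varphi$ and the data, but independent of $n$. The constants $C$ and $C_\Lambda$ may depend on $\varphi$, $T$ and the data, but not on $n$, $K$ or $R_0$. Only $C_\Lambda$ may depend on $\Lambda$. We omit the index $n$ until the last step, and write $\mathcal{G}=\mathcal{G}_n^\Lambda$. Put
\[
R_{j+1}=R_j^{1.03},\qquad \kappa_j=|\log R_j|^{-1/9},\qquad j\ge0 .
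\]
The numbers $\kappa_j$ form a decreasing geometric sequence, and $\kappa_0\to0$ as $R_0\to0$. We write $Q_r(t,x)=(t-r^2,t+r^2)\times B_r(x)$.

\medskip
\noindent\emph{Step 1: The sets that carry the force.} For $t\in\mathcal{G}$, let $\rho(t,x)$ be the largest number $\rho=2^{-k}\le R_0$ such that $x\notin Y_\rho(t)$. It exists because $e(t)\in L^2$. Put
\[
G=\{(t,x)\ |\ t\in\mathcal{G},\ \rho(t,x)>R_2\}.
\]
If $\rho=\rho(t,x)\le R_2$, then $x\in Y_{2\rho}(t)\setminus Y_\rho(t)$. Hence Corollary \ref{cor} and \eqref{bad} give
\begin{equation}\label{G}
\sup_n\|\nabla\vd\|_{L^6(G)}<\infty,\qquad |((0,T)\times\Omega)\setminus G|\le C/\Lambda+C_\Lambda R_0^2 .
\end{equation}

Let ${\rm osc}(t,x,\rho)$ be the mean value of $|\vd(t)-\vd_B(t)|$ over $B=B_{\rho/32}(x)$, where $\vd_B(t)$ is the mean value of $\vd(t)$ over $B$. A point $(t,x)$ with $t\in\mathcal{G}$ and $\rho=\rho(t,x)\le R_2$ is called \emph{active} if ${\rm osc}(t,x,\rho)>\rho^{1/100}$, and \emph{inactive} otherwise.

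At an inactive point, we use \eqref{off}, the bound $|\vd|\le\sqrt2$, and the inequality $\|\nabla g\|_{L^2}^2\le C\|g\|_{L^2}\|g\|_{W^{2,2}}$ on the unit ball. After scaling, they give
\[
\int_B|\nabla\vd|^2\le C\rho\,{\rm osc}(t,x,\rho)^{1/2}\le C\rho^{1+1/200}.
\]
For given $t$ and $\rho$, the inactive points are covered by $C_\Lambda/\rho$ such balls. Summation over $\rho$ and the Cauchy-Schwarz inequality yield
\begin{equation}\label{inact}
\int_{\{\rm inactive\}}|\vf|\le C_\Lambda R_0^{1/400}.
\end{equation}

Let $H$ be the set of $z\in\supp\varphi$ such that $\int_{Q_r(z)}q>Kr^3$ for some $r\le R_0$. By Vitali's lemma in the parabolic metric, $H$ is covered by cylinders $Q_{5r_i}(z_i)$ with $\sum r_i^3\le C/K$. Its time slices therefore satisfy $\tau(H_t)\le g(t)$, with $\int_0^Tg\le C/K$. By Lemma \ref{cont} and Jensen's inequality,
\begin{equation}\label{H}
\int_{H\cap(\mathcal{G}\times\Omega)}|\vf|\le C\Lambda K^{-\gamma}.
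\end{equation}

Finally, for $j\ge0$, let $A_j$ be the set of active points in $\supp\varphi\setminus H$ with $R_{j+3}<\rho(t,x)\le R_{j+2}$.

\medskip
\noindent\emph{Step 2: The set $A_j$ is at rest at the scale $R_j$.} We claim that
\begin{equation}\label{rest}
(t,x)\in A_j,\quad t'\in\mathcal{G},\quad|t'-t|<R_j^2\quad\Longrightarrow\quad x\in Y_r(t')\ \mbox{ for all }r\in[R_{j+1},R_j].
\end{equation}
Let $\rho=\rho(t,x)$. Since $(t,x)\notin H$, H\"older's inequality and \eqref{q} give $\int_{Q_{R_j}(t,x)}|\partial_t\vd|\le CKR_j^{17/5}$. As $\rho>R_{j+3}$ and $3.1\cdot1.03^3<17/5$,
\[
{\rm osc}(t',x,\rho)\ge\rho^{1/100}-CK\rho^{-3}R_j^{17/5}\ge\rho^{1/100}-CK\rho^{1/10}\ge\tfrac12\rho^{1/100}.
\]
Suppose that $x\notin Y_r(t')$. Since $r\ge R_{j+1}\ge\rho^{1/1.03}$, estimate \eqref{off} gives
\[
{\rm osc}(t',x,\rho)\le C(\rho/r)^{1/2}\le C\rho^{0.014}.
\]
These two inequalities are incompatible for small $R_0$, which proves \eqref{rest}.

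Let $(\alpha_{jl})_l$ be a smooth partition of unity in $t$, subordinate to open intervals $I_{jl}$ of length $R_j^2$. We require that each $t$ lies in at most two of these intervals and that $|\alpha_{jl}'|\le CR_j^{-2}$. Let $X^{jl}$ be the projection of $A_j\cap(I_{jl}\times\Omega)$ onto $\Omega$. We only consider those $l$ for which $X^{jl}\ne\emptyset$. For them $I_{jl}\subset(0,T)$, and the numbers
\[
M_{jl}=\int_{I_{jl}\times\Omega}q\qquad\mbox{satisfy}\qquad M_{jl}\ge|I_{jl}|,\qquad\sum_lM_{jl}\le C .
\]

In the next two steps we fix $j$ and $l$, and write $X,I,M,\kappa$ for $X^{jl},I_{jl},M_{jl},\kappa_j$. We denote by $X_s$ the open $s$-neighbourhood of $X$. The interval $I$ contains a time $t'\in\mathcal{G}$. By \eqref{rest} and Corollary \ref{cor}, for all $s\in[R_{j+1},R_j]$,
\begin{equation}\label{mink}
X\mbox{ can be covered by }C_\Lambda/s\mbox{ balls of radius }s,\qquad |X_s|\le C_\Lambda s^2 .
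\end{equation}

\medskip
\noindent\emph{Step 3: Cut-off functions and vector potentials.} We have $\log(R_j/R_{j+1})=0.03\,\kappa^{-9}$. The interval $[\kappa^{-4}R_{j+1},\kappa^2R_j]$ therefore contains at least $\kappa^{-8}$ radii of the form $r=2\pi2^{-k}$ for which the sets $X_{2r}\setminus X_{\kappa^4r}$ are disjoint. We choose one of these radii so that
\begin{equation}\label{ann}
\int_{I\times(X_{2r}\setminus X_{\kappa^4r})}q\le\kappa^8M .
\end{equation}

The test functions have to be solenoidal. We arrange this by returning their flux through thin periodic pipes, as in the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Let $g$ be the mollification at scale $\kappa$ of the periodic solution of $\Delta g_0=1-\delta_0$ on $\R^2/\mathbb{Z}^2$. Then $\Delta g=1$ outside the $\kappa$-neighbourhood of $\mathbb{Z}^2$, and
\[
\|\nabla g\|_{L^{3/2}(\R^2/\mathbb{Z}^2)}\le C,\qquad|\nabla^mg|\le C\kappa^{-m},\quad m=1,2,3 .
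\]
Put $\vc{b}^3(y)=(-\partial_2g,\partial_1g,0)(y_1,y_2)$, and define $\vc{b}^1,\vc{b}^2$ by cyclic permutation. For a shift $y_0\in[0,1]^3$, put
\[
\vc{a}^i(x)=r\,\vc{b}^i(y_0+x/r),\qquad a=r^{-1}\sum_i|\vc{a}^i| .
\]
These functions are well defined on $\Omega$, and $|\nabla^m\vc{a}^i|\le C\kappa^{-1-m}r^{1-m}$ for $m\le2$. Outside the \emph{pipes}, which are the $\kappa r$-neighbourhoods of three $r$-periodic families of lines, $\curl\vc{a}^i$ equals the coordinate vector $\vc{e}_i$.

Cover $X$ by $C_\Lambda/(\kappa r)$ balls of radius $\kappa r$. We say that such a ball is \emph{hit} if the concentric ball of radius $2\kappa r$ meets a pipe. Let $F=F_{jl}$ be the union of the balls of radius $6r$ centred at the centres of the hit balls. If $y_0$ is uniformly distributed, each ball is hit with probability at most $C\kappa^2$, and the expectation of $a(x)^{3/2}$ is at most $C$ for every $x$. By Markov's inequality, we can fix $y_0$ so that
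\[
\tau(F)\le C_\Lambda\kappa,\qquad\int_{I\times\Omega}a^{3/2}|\vf|\le CM .
\]
Lemma \ref{cont}, applied at a.a.\ $t\in I$, and H\"older's inequality then give
\begin{equation}\label{F}
\int_{I\times F}|\vf|\le C_\Lambda\kappa^\gamma M,\qquad\int_{I\times F}a\,|\vf|\le C_\Lambda\kappa^{\gamma/3}M .
\end{equation}

Let $X'$ be the set of points of $X$ at distance at least $4r$ from the centres of all hit balls. Choose $\chi_{jl}\in C^\infty(\Omega;[0,1])$ equal to $1$ on $X'_r$, supported in $X'_{2r}$, and such that $|\nabla^m\chi_{jl}|\le Cr^{-m}$ for $m\le2$. We have the following two properties:
\begin{equation}\label{geo}
\chi_{jl}=0\ \mbox{ at the points of }X_{\kappa r}\mbox{ that lie in a pipe},\qquad \chi_{jl}=1\ \mbox{ near }X_{\kappa r}\setminus F .
\end{equation}
Indeed, a point of the first kind lies within $2\kappa r$ of the centre of a hit ball, and a point of the second kind lies within $\kappa r$ of $X'$.

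We now set
\[
\chi_j=\sum_l\alpha_{jl}(t)\chi_{jl}(x),\qquad \chi=1-\prod_{j\ge0}(1-\chi_j)=\sum_{j,l}\alpha_{jl}\,\chi_{jl}\prod_{k<j}(1-\chi_k).
\]
Then $0\le\chi\le1$. By \eqref{mink},
\begin{equation}\label{supp}
|\{\chi\ne0\}|\le C_\Lambda R_0^2 .
\end{equation}
By \eqref{geo}, $\chi=1$ on $A_j\setminus\bigcup_l(I_{jl}\times F_{jl})$. Hence \eqref{F} implies
\begin{equation}\label{act}
\sum_j\int_{A_j}(1-\chi)|\vf|\le C_\Lambda\kappa_0^\gamma .
\end{equation}

\medskip
\noindent\emph{Step 4: The momentum equation.} Put $\phi=\alpha_{jl}\,\varphi\prod_{k<j}(1-\chi_k)$. We have $|\nabla^m\chi_k|\le CR_{k+1}^{-m}$, $|\partial_t\chi_k|\le CR_k^{-2}$ and $R_{k+1}\le R_k/2$. Leibniz' rule therefore gives
\[
|\nabla^m\phi|\le CR_j^{-m}\quad(m\le2),\qquad|\partial_t\phi|\le CR_j^{-2}.
\]
Define the smooth fields
\[
\vc{A}=\chi_{jl}\sum_i\phi_i\,\vc{a}^i,\qquad\vv=\curl\vc{A}.
\]
They are supported in $I\times X_{2r}$, and they satisfy
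\[
|\vv|\le C\kappa^{-2},\qquad|\nabla\vv|+|\partial_t\vc{A}|\le C\kappa^{-3}r^{-1}.
\]
We use $\vv$ as a test function in the approximate momentum equation. Since $\iint\vu\cdot\partial_t\vv=\iint\curl\vu\cdot\partial_t\vc{A}$, we deduce from \eqref{q} that
\[
\Big|\iint\vf\cdot\vv\Big|\le\frac C{\kappa^3r}\int_{I\times X_{2r}}q^{1/2}+\frac C{\kappa^2}\int_{I\times X_{2r}}q^{4/5}.
\]
In the first integral we split $X_{2r}$ into $X_{2r}\setminus X_{\kappa^4r}$ and $X_{\kappa^4r}$. By \eqref{ann}, \eqref{mink} and $|I|\le M$, each part contributes at most $C_\Lambda\kappa^4rM$. The second integral is at most $C_\Lambda r^{2/5}M$, and $r^{2/5}\le\kappa^3$. Therefore
\begin{equation}\label{fv}
\Big|\iint\vf\cdot\vv\Big|\le C_\Lambda\kappa M .
\end{equation}

On the other hand,
\[
\vv-\chi_{jl}\phi=\sum_i\Big(\chi_{jl}\phi_i(\curl\vc{a}^i-\vc{e}_i)+\phi_i\nabla\chi_{jl}\times\vc{a}^i+\chi_{jl}\nabla\phi_i\times\vc{a}^i\Big).
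\]
By \eqref{geo} and $r\le\kappa^2R_j$, this yields
\[
|\vv-\chi_{jl}\phi|\le C\,1_I(t)\Big(\kappa^{-2}1_{X_{2r}\setminus X_{\kappa r}}+a\,1_F+\kappa\Big).
\]
Combining this with \eqref{ann}, \eqref{F} and \eqref{fv}, we find $|\iint\chi_{jl}\,\vf\cdot\phi|\le C_\Lambda\kappa_j^{\gamma/3}M_{jl}$. We sum over $l$ and $j$, using dominated convergence, and obtain
\begin{equation}\label{key}
\Big|\iint\chi\,\vf\cdot\varphi\Big|\le C_\Lambda\kappa_0^{\gamma/3}.
\end{equation}

\medskip
\noindent\emph{Step 5: Conclusion.} We restore the index $n$ and put $\beta_n=(1-\chi)1_G$. By \eqref{bad} and the bound on $\vf_n$ in $L^2(0,T;L^1)$, the times outside $\mathcal{G}$ contribute at most $C\Lambda^{-1/2}$ to $\iint|\vf_n|$. Every other point of $\supp\varphi\setminus G$ is inactive, or belongs to $H$, or belongs to some $A_j$. Thus \eqref{inact}, \eqref{H}, \eqref{act} and \eqref{key} give
\begin{equation}\label{err}
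\Big|\iint(1-\beta_n)\vf_n\cdot\varphi\Big|\le C\Lambda^{-1/2}+C\Lambda K^{-\gamma}+C_\Lambda\big(R_0^{1/400}+\kappa_0^{\gamma/3}\big).
\end{equation}
Next,
\[
\beta_n\vf_n=(\nabla\vd)^t\vh_n+\beta_n(\nabla\vd_n-\nabla\vd)^t\vh_n-(1-\beta_n)(\nabla\vd)^t\vh_n .
\]
The first term converges to $(\nabla\vd)^t\vh$ weakly in $L^1$. The second tends to $0$ in $L^1$, because $\beta_n(\nabla\vd_n-\nabla\vd)\to0$ in $L^2$ by \eqref{ae}, \eqref{G} and Vitali's theorem. By \eqref{G} and \eqref{supp}, the $L^1$ norm of the third is at most
\begin{equation}\label{err2}
C\sup\big\{\|\nabla\vd\|_{L^2(D)}\ \big|\ D\subset(0,T)\times\Omega,\ |D|\le C/\Lambda+C_\Lambda R_0^2\big\}.
\end{equation}
Hence $\limsup_n|\iint(\vf_n-(\nabla\vd)^t\vh)\cdot\varphi|$ is bounded by the sum of \eqref{err2} and the right-hand side of \eqref{err}. We let $R_0\to0$, then $K\to\infty$, and finally $\Lambda\to\infty$.
\end{proof}

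Since $\vf_n$ is bounded in $L^2(0,T;L^1)$, the conclusion of Proposition \ref{force} extends to test functions that do not vanish at $t=0$. All other terms of the momentum equation converge as well, and we obtain \eqref{w2}.

\subsection{The energy and entropy inequalities}

We use the following elementary fact. If $g_n\rightharpoonup g$ in $L^2$, and if the symmetric matrices $B_n\ge0$ converge to $B$ boundedly and in measure, then $B_n^{1/2}g_n\rightharpoonup B^{1/2}g$ in $L^2$. Hence
\[
\iint Bg\cdot g\le\liminf_{n\to\infty}\iint B_ng_n\cdot g_n .
\]
This applies to $\DD_n$. By \eqref{ae} and Fatou's lemma, \eqref{en} then gives \eqref{mech}. Adding the two inequalities in \eqref{en} before passing to the limit, we obtain \eqref{w4}. The lower bound $\vt\ge\underline\vt$ is preserved.

Finally, we test \eqref{ent} by $\varphi\ge0$. The left-hand side and the initial term converge. On the right-hand side,
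\[
\min\{\DD_n,\ep_n^{-1}\}\ge1_{\{\DD_n\le1/\ep_n\}}\DD_n,
\]
and the indicator function tends to $1$ in measure, because $\DD_n$ is bounded in $L^1$. As $1/\vt_n\to1/\vt$ boundedly and a.e., the same fact yields \eqref{w3}. This completes the proof of Theorem \ref{main}.

\end{document}
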